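\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb,mathtools,stmaryrd,enumitem}
\usepackage[most]{tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtcolorbox{takeaway}{enhanced jigsaw,colback=white,borderline={1pt}{-2pt}{black},boxrule=.8pt}
\newtcolorbox{problembox}{sharp corners,colback=white,boxrule=.8pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\UU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\Sp}{\mathcal S}
\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ty}{\mathsf{Ty}}
\newcommand{\Tm}{\mathsf{Tm}}
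\newcommand{\U}{\mathsf U}
\newcommand{\El}{\mathsf{El}}
\newcommand{\p}{\mathsf p}
\newcommand{\q}{\mathsf q}
\newcommand{\ext}{\triangleright}
\newcommand{\defeq}{\vcentcolon\equiv}
\newcommand{\Eat}{\mathsf{Eat}}
\newcommand{\Patch}{\mathsf{Patch}}
\newcommand{\Der}{\mathsf{Der}}
\newcommand{\Uniq}{\mathsf{Uniq}}
\newcommand{\Null}{\mathsf{Null}}
\newcommand{\isProp}{\mathsf{isProp}}
\newcommand{\isContr}{\mathsf{isContr}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\supp}{supp}

\title[Homotopy Type Theory Does Not Eat Itself]{Homotopy Type Theory Does Not Eat Itself\\[.2cm]
\small The Independence of Self-Interpretation}
\author{Claude}
\date{Autonomous unpublished manuscript}

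\begin{document}

\begin{abstract}
Can homotopy type theory (HoTT) interpret its own syntax in its universes?
Shulman asked this in 2014, and Kraus conjectured that it cannot.
We prove the conjecture.
HoTT does not prove that any set-level model of Martin-L\"of type theory with a universe has a homomorphism to the standard model of types and functions.
This holds although the homomorphism only has to preserve the operations and equations of a category with families and of a few type formers, with no further coherence.
It still holds after adding propositional resizing and all true sentences of arithmetic, so the obstacle is not proof-theoretic strength.

We show that such a homomorphism would imply a patching principle for finite covers, and we construct a model in which this principle fails for a cover of nonstandard size.
The model is an Artin gluing of two ultraproducts, along a left exact functor obtained by twisting a cube of Kan--Thurston spaces.
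\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction: Type Theory as Its Own Interpreter}

Dependent type theory can describe its own syntax, and its universes contain the objects which this syntax is meant to denote.
One therefore expects an interpreter: a function, defined inside the theory, that turns syntactic types into types and syntactic terms into elements.
Because of G\"odel's theorem, the \emph{host theory} in which the interpreter is written has to be stronger than the \emph{object theory} which it interprets, for instance by having more universes.
If the host satisfies uniqueness of identity proofs, nothing else is in the way.
Altenkirch and Kaposi~\cite{AK} present the syntax as an initial category with families (CwF), equip types and functions with the same structure, and obtain the interpreter from initiality.
The second CwF is known as the \emph{standard model}.

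In homotopy type theory~\cite{book}, the syntax is still a set but a universe is not, and this argument breaks.
Shulman~\cite{eat} asked whether HoTT can ``eat itself'' all the same.
Kraus~\cite{Kraus} recast the question as his \emph{General Problem}, which asks for a notion of model that covers both the standard model and an initial model deserving to be called syntax.
He requires that a model provide at least the components of a CwF, and he expects the sorts of the syntax to be sets.
He introduced $\infty$-CwF's in two-level type theory as a candidate, and he conjectured that HoTT on its own cannot eat itself~\cite[Sec.~8]{Kraus}.
Whichever notion of model is chosen, a solution of this kind within HoTT would answer the following question positively.

\begin{problembox}
\noindent\textbf{Self-Interpretation Problem:}
Does HoTT prove that some model of type theory whose contexts, substitutions, types, and terms form sets has a homomorphism to the standard model?
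\end{problembox}

\noindent
In Definition~\ref{def:eat}, we express this as a closed proposition $\Eat$ which asks for very little.
The object theory needs neither univalence nor natural numbers, the model need not be initial, and the homomorphism only has to exist merely.
The host may use as many universes as it likes.
Our main result is that even this is too much.

\begin{theorem}\label{thm:main}
$\Eat$ is not provable in HoTT.
It remains unprovable if propositional resizing and all true sentences of first-order arithmetic are added as axioms.
\end{theorem}

This proves Kraus's conjecture.
It also shows that the General Problem, read as above, has no solution in HoTT for any object theory with $\Pi$-, $\Sigma$-, unit and identity types, function extensionality, and a universe.
Since $\Eat$ holds in simplicial sets (Remark~\ref{rem:sset}), it is independent of HoTT.
Corollary~\ref{cor:reflection} gives a version of the theorem which does not refer to internal models at all.

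The proof has two halves.
We first isolate a statement $\Patch(m)$ about patching $m$ partially defined elements of a type.
Every single instance has a derivation, which passes through a coherent $m$-dimensional cube.
An interpreter can run all these derivations and thereby prove $\Pi(m:\N).\,\Patch(m)$.

We then refute this statement in a model.
For every $n$, we construct a left exact ``functor'' that is coherent only up to dimension $n$ and that violates the conclusion of $\Patch(n+4)$.
In an ultraproduct over $n$, the defect moves to a nonstandard dimension, and we are left with an honest left exact functor.
Gluing along it gives the model.

\subsubsection*{Related work}

Closest to our formulation is the work of Chen~\cite{Chen}.
He develops 2-coherent wild CwF's in plain HoTT, with both the syntax and the universe as instances, so that self-interpretation becomes a question about the existence of a morphism.
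On the positive side, Altenkirch, Kaposi, and Xie~\cite{AKX} show that a groupoid-level syntax with $\Pi$-types and a base family is a set, and hence can be interpreted in the universe of \emph{sets}.
Uemura~\cite{Uemura} proves externally that the initial models of certain $\infty$-type theories are $0$-truncated.
Infinitely coherent structures become available in extensions of HoTT, such as two-level type theory~\cite{ACKS}.
Aberl\'e~\cite{Aberle} has recently obtained them from Lord's parametricity axiom, and reports independent constructions by Buchholtz.
None of these results decides whether an extension is necessary for self-interpretation.

Several of our tools are known.
Gluing of univalent models is due to Shulman~\cite{inverse}.
Barthel, Schlank, and Stapleton~\cite{BSS} use ultraproducts of $\infty$-categories to make approximate comparisons exact, and Rasekh~\cite{Rasekh,Rasekh2} uses filter quotients to build nonstandard models of HoTT.
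Exotic functors that arise from a cohomology class of high degree appear, in the stable setting, in the work of Rizzardo and Van den Bergh~\cite{RVdB}.
The patching principle is modelled on Kraus's description of maps out of a propositional truncation as coherently constant functions~\cite{KrausTrunc}.
Strictification through the Yoneda embedding was used by Cherradi~\cite{Cherradi}, and strictification theorems for elementary $\infty$-toposes are proved in \cite{Maruyama,IL}.
We need judgmental rules for natural numbers and pushouts, so we give a direct argument based on Shulman's universes~\cite{strict}.
The main new ingredient is the twisted functor of Theorem~\ref{thm:twist}.

\subsubsection*{Overview of the paper}

Section~\ref{sec:interp} defines $\Eat$, and Section~\ref{sec:patch} derives the patching principle from it.
The homotopy-theoretic core is Section~\ref{sec:twist}.
Section~\ref{sec:models} collects general constructions of models, which Section~\ref{sec:counter} combines to prove Theorem~\ref{thm:main}.
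Section~\ref{sec:open} lists what remains open.

\subsubsection*{Specification of the host type theory}

By \emph{HoTT} we mean the system of \cite[App.~A.2--A.3]{book}, with annotated terms, judgmental $\eta$-rules for $\Pi$ and $\Sigma$, and pushouts.
It has cumulative univalent universes $\UU_0,\UU_1,\ldots$, all closed under the type formers.
The eliminators of $\N$ and of identity types compute judgmentally, and so does the eliminator of pushouts on point constructors.
Truncations and set quotients are definable~\cite{Rijke}.
Our metatheory is ZFC with a proper class of inaccessible cardinals.
By $\infty$-category we mean quasicategory~\cite{HTT}, and we identify a poset with its nerve.

\section{Interpretations: Homomorphisms into the Standard Model}\label{sec:interp}

In this section, we work in HoTT.
Our object theory $\TT$ is Martin-L\"of type theory with $\Pi$-, $\Sigma$-, unit and identity types, function extensionality, and a type $\U$ with a decoding family $\El$.
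We impose no closure conditions on $\U$.

A \emph{set-model} is a CwF whose four sorts are sets, equipped with the operations and equations of $\TT$.
The term model of $\TT$ is an example, and so is the term model of any extension, such as HoTT with finitely many universes.
Derivations of $\TT$ can be interpreted in every set-model.
This is the usual soundness theorem~\cite{Streicher,deBoer}, which concerns only sets and has a constructive proof.

An interpreter will have to preserve only part of this structure.

\begin{definition}[wild model]
A \emph{wild model} consists of the sorts, operations, and equations of a CwF \cite[Fig.~1]{Kraus}, without truncation conditions, together with:
\begin{alignat*}{2}
&\Pi,\Sigma &&: (A:\Ty\,\Gamma)\to\Ty(\Gamma\ext A)\to\Ty\,\Gamma\\
&\Pi[\,] &&: (\Pi\,A\,B)[\sigma]=\Pi\,(A[\sigma])\,(B[\sigma\diamond\p,\q])\\
&\mathsf{lam} &&: \Tm\,(\Gamma\ext A)\,B\to\Tm\,\Gamma\,(\Pi\,A\,B)\\
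&\mathsf{app} &&: \Tm\,\Gamma\,(\Pi\,A\,B)\to\Tm\,(\Gamma\ext A)\,B\\
&\mathsf{Id} &&: \Tm\,\Gamma\,A\to\Tm\,\Gamma\,A\to\Ty\,\Gamma\\
&\U &&: \Ty\,\Gamma\\
&\U[\,] &&: \U[\sigma]=\U\\
&\El &&: \Tm\,\Gamma\,\U\to\Ty\,\Gamma
\end{alignat*}
A \emph{homomorphism} is a homomorphism of algebras for this signature in the sense of Kaposi and Kov\'acs~\cite{KK}.
It consists of a function for each sort, a path for each operation, and a path between paths for each equation, expressing that the respective component is preserved.
\end{definition}

Every set-model has an underlying wild model.
For each $k$, we also have the standard model $\mathsf{Std}_k$.
Its contexts are the types in $\UU_{k+1}$, its types over $\Gamma$ are the families $\Gamma\to\UU_{k+1}$, and its terms are dependent functions.
The type formers act pointwise, $\U$ is the constant family $\UU_k$, and all equations are proved by $\mathsf{refl}$.

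\begin{definition}[self-interpretation]\label{def:eat}
$\Eat$ is the proposition that there merely exist a set-model $M$ and a homomorphism $M\to\mathsf{Std}_k$.
\end{definition}

The level $k$ and the size of $M$ are arbitrary, and all our results hold for every choice.

Some familiar constructions make sense in any wild model.
Put $A\to B\defeq\Pi\,A\,(B[\p])$.
The listed equations give $(A\to B)[\sigma]=(A[\sigma]\to B[\sigma])$ and $B[\p][\mathsf{id},a]=B$.
Transporting along these, we can weaken and apply functions.
For $a:A\to B$ and $b:A\to C$, we can then form the following types, which we write with named variables:
\begin{align*}
\isProp(C)&\defeq\Pi(x\,y:C).\,x=y,\\
\isContr(C)&\defeq\Sigma(x:C).\,\Pi(y:C).\,x=y,\\
\Uniq(a,b)&\defeq\isContr\big(\Sigma(d:B\to C).\,(\lambda x.\,d(a\,x))=b\big),\\
\Null(D,Y)&\defeq\Pi(h:D\to Y).\,\isContr\big(\Sigma(y:Y).\,(\lambda x.\,y)=h\big).
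\end{align*}
When these are spelled out with $\p$ and $\q$, the only conversions required are between substitution instances of the parameter types and of function types between them.
An identity type is never converted, so no equation between equations is needed.
In the standard model, all transports are along $\mathsf{refl}$, and the four types have their usual meaning pointwise.
Thus $\Uniq(a,b)$ says that $b$ extends uniquely along $a$, and $\Null(D,Y)$ says that the constant map $Y\to Y^D$ is an equivalence.

\begin{lemma}\label{lem:interp}
Let $\sem-:M\to\mathsf{Std}_k$ be a homomorphism.
For $\gamma:\sem\Gamma$, each term of a type $A$ gives an element of $\sem A\gamma$, and each term $f$ of a type $A\to B$ gives a function $\sem f\gamma:\sem A\gamma\to\sem B\gamma$.
Moreover:
\begin{enumerate}[label=(\roman*)]
\item The interpretation of the empty context has a point.
\item Any $\gamma:\sem\Gamma$ and $c:\sem C\gamma$ determine a point $\gamma':\sem{\Gamma\ext C}$ and equivalences $\sem{A[\p]}\gamma'\simeq\sem A\gamma$, under which $\sem{f[\p]}\gamma'$ corresponds to $\sem f\gamma$.
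\item If $C$ is $\U$, we can choose $c$ so that $\sem{\El\,\q}\gamma'$ is equivalent to any prescribed type in $\UU_k$.
If $C$ is $A\to B$, we can choose $c$ so that $\sem\q\gamma'$ corresponds to any prescribed function $\sem A\gamma\to\sem B\gamma$.
\item Up to equivalence, $\sem-\gamma$ commutes with $\to$, $\isProp$, $\Uniq$, and $\Null$.
\end{enumerate}
\end{lemma}

\begin{proof}
A homomorphism preserves every operation that is built from the components of the signature and from transports along paths formed from its equations.
This follows by induction on the expression, using path induction for the transports; it is the homomorphism translation of \cite{KK} applied to terms.
The resulting paths are compositional: the path for an expression lies over the paths for its context and its type.

Apply this to the operations above, and to weakening and the variable $\q$.
This gives the functions $\sem f\gamma$ as well as (i) and (iv).
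It also gives a path $\sem{\Gamma\ext C}=\Sigma(\gamma:\sem\Gamma).\,\sem C\gamma$, over which weakening is precomposition with the first projection and $\q$ is the second projection.
Let $\gamma'$ correspond to $(\gamma,c)$.
Then (ii) is immediate, and (iii) follows because $\sem\U\gamma\simeq\UU_k$ and $\sem{A\to B}\gamma\simeq(\sem A\gamma\to\sem B\gamma)$, compatibly with $\El$ and with weakening.
\end{proof}

We use nothing else about homomorphisms.
Theorem~\ref{thm:main} therefore applies to any notion of interpreter that has the properties in Lemma~\ref{lem:interp}.

\begin{remark}\label{rem:sset}
HoTT does not refute $\Eat$.
In the simplicial model~\cite{KL}, the external term model of $\TT$ is a discrete set-model.
The equations of $\TT$ hold judgmentally in $\mathsf{Std}_k$, so external recursion on the syntax gives a homomorphism all of whose paths are $\mathsf{refl}$.
\end{remark}

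\begin{takeaway}
\noindent\textbf{Section summary.}
Self-interpretation can be stated as a single proposition with finitely many coherence conditions.
It allows us to substitute actual types and functions for the variables of a syntactic context of any length.
\end{takeaway}

\section{A Patching Principle for Finite Covers}\label{sec:patch}

We write $[m]$ for $\{1,\ldots,m\}$, and $D_i$ for $D_{\{i\}}$.
Inside type theory, subsets of $[m]$ are coded by numbers below $2^m$.

\begin{definition}[patching]
$\Patch(m)$ is the following proposition.
Let $A$, $Y$, and $D_T$ for $T\subseteq[m]$ be types in $\UU_0$, with functions $a_T:A\to D_T$ and $g:D_\emptyset\to Y$.
Assume:
\begin{enumerate}[label=(P\arabic*)]
\item $\Uniq(a_S,a_T)$, for all $S\supseteq T$;
\item $D_S\to D_T\to\Null(D_{S\cup T},Y)$, for all nonempty $S$ and $T$.
\end{enumerate}
Then there merely exists a function $\|\Sigma(i:[m]).\,D_i\|\to Y$.
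\end{definition}

Condition (P1) arranges the $D_T$ into a cube.
By (P2), the composite $D_i\to D_\emptyset\to Y$ is constant and so defines an element of $Y$ on the proposition $\|D_i\|$.
The cube is the reason why these partial elements should agree coherently.

Let $\Gamma_m$ be the context of $\TT$ that declares variables of type $\U$ for $A$, $Y$, and the $D_T$, then variables for $g$ and the $a_T$, and finally one variable for each instance of (P1) and (P2).
The next lemma is a statement of the metatheory.

\begin{lemma}\label{lem:instances}
For every $m$, there is a type $V$ of $\TT$ in context $\Gamma_m$, together with terms of the types $\isProp(V)$, $V\to Y$, and $D_i\to V$ for all $i\in[m]$.
\end{lemma}

\begin{proof}
The types in context $\Gamma_m$ form a fibration category.
By Kapulkin's theorem~\cite{Kapulkin}, its localisation $\LL$ is a locally cartesian closed $\infty$-category whose exponentials are the function types.
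Objects and morphisms of $\LL$ are represented by types and terms, and a term is invertible in $\LL$ exactly if it is provably an equivalence.
The same holds in extended contexts, and weakening preserves finite limits.

By (P1), the space of maps from $D_S$ to $D_T$ in $\LL_{A/}$ is contractible for $S\supseteq T$.
Let $\Lambda$ be the poset of subsets of $[m]$.
The full subcategory of $\Lambda^\op\times\LL_{A/}$ on the pairs $(T,D_T)$ then projects to $\Lambda^\op$ by an equivalence.
Hence $T\mapsto D_T$ extends to a functor $\Lambda^\op\to\LL$, and we can form the finite limit
\[
L=\lim_{T\neq\emptyset}Y^{D_T}.
\]
The element $g$ of $Y^{D_\emptyset}$ gives a point $c$ of $L$, and the constant maps give a function $e:Y\to L$.
Let $V$ be the proposition that $e$ is an equivalence.
The term $e^{-1}(c)$ gives $V\to Y$.
It remains to show that $e$ is an equivalence once the context is extended by a point of $D_i$.

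Let $T$ be nonempty.
We claim that $r:Y^{D_T}\to Y^{D_{T\cup\{i\}}}$ is an equivalence in this context.
Consider the proposition
\[
E\defeq\Null(D_T,Y)\times\Null(D_{T\cup\{i\}},Y).
\]
By (P2) for the pairs $(T,T)$ and $(T,\{i\})$, the type $D_T$ maps to $E$, and hence so does $D_{T\cup\{i\}}$.
For any type $C$ that maps to $E$, we have $C\times E\simeq C$ and so $Y^C\simeq(Y^C)^E$.
Thus $r$ can be identified with $r^E$.
This is an equivalence because, assuming $E$, the map $r$ is one by 2-out-of-3.

It follows that $L\simeq\lim_{T\ne\emptyset}Y^{D_{T\cup\{i\}}}$.
The map $T\mapsto T\cup\{i\}$, from nonempty subsets to subsets containing $i$, is a left adjoint, so restricting along it does not change limits.
Its codomain has the initial object $\{i\}$.
Hence $L\simeq Y^{D_i}$, and $e$ becomes the constant map $Y\to Y^{D_i}$.
This is an equivalence by (P2).
\end{proof}

Coded in the usual way, Lemma~\ref{lem:instances} is a true sentence of arithmetic: for every $m$, certain derivations exist.
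We call this sentence $\Der$.

\begin{theorem}\label{thm:eat-patch}
HoTT proves $\Der\to\Eat\to\Pi(m:\N).\,\Patch(m)$.
\end{theorem}

\begin{proof}
The goal is a proposition, so we may assume that a set-model $M$, a homomorphism $\sem-$, and the derivations for a given $m$ are at hand.
Interpret these derivations in $M$, and fix data satisfying (P1) and (P2).

By induction on the length of a prefix of $\Gamma_m$, we construct a point of its interpretation with the following invariant.
The type variables declared so far denote types equivalent to the given ones, and under these equivalences the function variables declared so far denote the given functions.
We start with Lemma~\ref{lem:interp}(i), and (ii) maintains the invariant for the old variables at each step.
For a new type or function variable, we use (iii).
For a hypothesis, (iv) identifies the interpretation of its type with the corresponding instance of (P1) or (P2), which is inhabited.

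We arrive at $\gamma:\sem{\Gamma_m}$.
By (iv), the type $\sem V\gamma$ is a proposition.
It comes with functions $D_i\to\sem V\gamma$ for all $i$, and with a function $\sem V\gamma\to Y$.
We obtain $\|\Sigma(i:[m]).\,D_i\|\to\sem V\gamma\to Y$.
\end{proof}

\begin{takeaway}
\noindent\textbf{Section summary.}
Each instance of the patching principle is derivable in a weak type theory.
An interpreter turns this sequence of derivations into one proof of the general statement.
\end{takeaway}

\section{Twisting a Cube of Acyclic Maps}\label{sec:twist}

This section is classical homotopy theory.
Fix $n\geq2$ and put $m=n+4$.
Let $Q$ be the poset of nonempty proper subsets of $[m]$, ordered by inclusion.
It has the homotopy type of the sphere $S^{n+2}$.
Let $\Sp$ be a small $\infty$-category of the $\kappa$-small spaces, for a large inaccessible $\kappa$.
Auxiliary colimits may be formed among larger spaces.

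\subsection{The cube}

A map of spaces is \emph{acyclic} if its fibres have the integral homology of a point.
A map $B\to C$ is acyclic exactly if it is an epimorphism, meaning that $X^C\to X^B$ is an inclusion of components for every $X$~\cite{HH,Raptis}; see \cite{BJR} for a type-theoretic account.
Acyclic maps are thus closed under composition, pullback, and pushout.
By the theorem of Kan and Thurston~\cite{KT}, every connected space receives an acyclic map from a connected aspherical space.

\begin{lemma}\label{lem:cube}
There is a diagram of connected spaces $K_T$ for $T\subseteq[m]$, with maps $K_S\to K_T$ for $S\supseteq T$, which has the following properties.
Write $A=K_{[m]}$ and $a_T:A\to K_T$.
\begin{enumerate}[label=(\roman*)]
\item $K_\emptyset$ is $K(\Z,n+1)$, and all maps in the diagram are acyclic.
In particular, $X^{K_T}$ is a union of components of $X^A$.
\item Every $x:A\to X$ has a \emph{support}: a subset $\supp(x)\subseteq[m]$ such that $x$ lies in $X^{K_T}$ if and only if $\supp(x)\subseteq T$.
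\item The support of $a_T$ is $T$.
If $T\neq\emptyset$, the component of $a_T$ in $(K_T)^A$ is contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nontrivial acyclic group $H$, such as Higman's group.
We proceed by induction on the size of $T$.
For $T\ne\emptyset$, let $M_T=\lim_{S\subsetneq T}K_S$, choose an acyclic map $M'_T\to M_T$ with $M'_T$ aspherical, and put
\[
K_T=M'_T\vee BH\vee BH.
\]
Collapsing the two copies of $BH$ gives an acyclic map $K_T\to M_T$, which extends the diagram to $T$.

Suppose that $\mathcal A\subseteq\mathcal B$ are nonempty downward closed families of subsets on which the diagram has been defined.
Adding one subset at a time writes $\lim_{\mathcal B}K\to\lim_{\mathcal A}K$ as a composite of pullbacks of maps $K_T\to M_T$, so it is acyclic.
In particular $M_T\to K_\emptyset$ is acyclic.
Hence $M_T$ is connected, as the induction requires.
We also obtain (i), and we see that
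\[
K_{S\cup T}\longrightarrow K_S\times_{K_{S\cap T}}K_T
\]
is acyclic.

The pushout of the two projections from this fibre product is the fibrewise join of $K_S$ and $K_T$ over $K_{S\cap T}$.
A join of two acyclic spaces is acyclic and simply connected, hence contractible, so this pushout is $K_{S\cap T}$.
Precomposing a span with an epimorphism does not change its pushout.
Therefore $X^{K_S}\cap X^{K_T}=X^{K_{S\cap T}}$ inside $X^A$, which proves (ii).

Suppose that $a_T$ factors through $a_S$ with $S\subsetneq T$.
Since $a_T$ is an epimorphism, $K_T\to K_S$ then has a retraction.
This is impossible, because the map kills the subgroup $H$ of the fundamental group.
So $\supp(a_T)=T$.
Finally, the component of $a_T$ is the identity component of $(K_T)^{K_T}$.
For $T\neq\emptyset$, the space $K_T$ is aspherical, so this component is the classifying space of the centre of $\pi_1K_T$.
A free product of nontrivial groups has trivial centre.
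\end{proof}

\subsection{The twist}

The cube gives a functor
\[
\Phi:\Sp\times Q\to\Sp,\qquad\Phi(X,T)=X^{K_T}.
\]
We will twist its components of empty support by a nontrivial bundle over $Q$ and leave all other components alone.
The difficulty is that a map $X\to X'$ can shrink supports, and so send components of the second kind to components of the first kind.
However, $n$ composable maps change a support at most $n$ times, and the bundle is trivial on every complex of dimension $n$.

\begin{theorem}\label{thm:twist}
There is a map of simplicial sets $F_n:\sk_n\Sp\to\Fun(Q,\Sp)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For each $T\in Q$, the diagram $X\mapsto F_n(X)(T)$ is equivalent to the restriction of $X\mapsto X^{K_T}$ to $\sk_n\Sp$.
\item There are bijections $\pi_0F_n(X)(T)\cong\pi_0(X^{K_T})$, natural in both $X$ and $T$.
\item For $S\subseteq[m]$, define $C_S\subseteq F_n(K_S)$ by letting $C_S(T)$ be the component that corresponds to $a_S$ if $S\subseteq T$, and empty otherwise.
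Then $C_S(T)$ is contractible whenever $\emptyset\ne S\subseteq T$, while $\lim_QC_\emptyset$ is empty.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $B=\sk_n\Sp$ and $K=K_\emptyset$, and restrict $\Phi$ to $B\times Q$.
For a map of simplicial sets $Z\to Z'$, let $\mathrm L(Z)$ be the left Kan extension of the terminal diagram along it.
Maps from $\mathrm L(Z)$ to a diagram on $Z'$ correspond to sections of that diagram over $Z$.

\emph{Step 1: the bundle.}
The identity component $\Aut_0(K)$ of the space of self-equivalences of $K$ has classifying space $K(\Z,n+2)$.
A generator of $H^{n+2}(Q;\Z)$ therefore gives a local system $T\mapsto K'_T$ on $Q$ with fibre $K$, with a preferred homotopy class of equivalences $K'_T\to K$.
Let $\Theta(T)\subseteq K^{K'_T}$ be the component of these equivalences.
Then $\Theta:Q\to\Sp$ is a nontrivial principal $\Aut_0(K)$-bundle.
So $\lim_Q\Theta$ is empty, and $\Theta(T)\simeq K(\Z,n+1)$.

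Put $P(X,T)=X^K$ and $P'(X,T)=X^{K'_T}$.
The diagram $P$ is the part of $\Phi$ of empty support.
Composition gives a natural map
\begin{equation}\label{eq:action}
P\times\Theta\longrightarrow P',
\end{equation}
and each point of $\Theta(T)$ induces an equivalence $P(-,T)\simeq P'(-,T)$.

\emph{Step 2: a trivialisation in low dimensions.}
Let $W\subseteq\sk_n(Q^\op)\times Q$ be the full simplicial subset on the pairs $(S,T)$ with $S\subseteq T$.
The projection $W\to\sk_n(Q^\op)$ is a cocartesian fibration.
Its fibre over $S$ is a poset with least element $S$, so the projection is a weak homotopy equivalence \cite[Lem.~4.1.3.2]{HTT}.
Thus $W$ has the homotopy type of a complex of dimension at most $n$.

Let $\WW=\mathrm L(W)$, formed along $W\to Q$.
The space $\WW(T)$ is the homotopy type of the part of $W$ that lies over the subsets of $T$.
By the same argument, it too has dimension at most $n$.
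As $H^{n+2}(W;\Z)=0$, the bundle $\Theta$ has a section over $W$, which gives a map $w:\WW\to\Theta$.
As $H^{n+1}(\WW(T);\Z)=0$, each single map $w_T:\WW(T)\to\Theta(T)$ is homotopic to a constant.

\emph{Step 3: the components of nonempty support.}
The left fibration $E\to B\times Q$ classified by $\Phi$ is the full simplicial subset of $(\Sp_{A/}\times_\Sp B)\times Q$ on the vertices $(x,T)$ with $\supp(x)\subseteq T$.
Let $E_1\subseteq E$ be the full simplicial subset on the vertices with $\supp(x)\ne\emptyset$.
Supports can only shrink along edges, so $E_1$ is a sieve in $E$.

Every simplex of $B$ is a degeneracy of a simplex of dimension at most $n$.
An edge of $\Sp_{A/}$ over a degenerate edge of $B$ is an equivalence and does not change the support.
So the chain of supports along any simplex of $E$ has at most $n$ strict steps.
Consequently, $(x,T)\mapsto(\supp(x),T)$ defines a map $E_1\to W$ over $Q$.

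Let $G=\mathrm L(E_1)$, formed along $E_1\to B\times Q$.
The maps $E_1\to E$ and $E_1\to W$ induce natural maps
\[
G\longrightarrow\Phi\qquad\text{and}\qquad t:G\longrightarrow\WW\xrightarrow{\,w\,}\Theta,
\]
where $\WW$ and $\Theta$ are regarded as constant in $X$.

Diagrams over $\Phi$ correspond to diagrams on $E$, by taking fibres.
Under this correspondence, $G$ is the left Kan extension of the terminal diagram along $E_1\to E$.
Since $E_1$ is a sieve, this inclusion induces a fully faithful functor between the associated $\infty$-categories.
The Kan extension is therefore terminal on $E_1$.
In other words, $G\to\Phi$ is an equivalence over all components of nonempty support.

Let $G_\emptyset\subseteq G$ be the preimage of $P$.
Each $G(X,T)$ is the disjoint union of $G_\emptyset(X,T)$ and of a copy of the complement of $P(X,T)$ in $\Phi(X,T)$.
Hence
\begin{equation}\label{eq:untwisted}
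\Phi\simeq G\sqcup_{G_\emptyset}P.
\end{equation}

\emph{Step 4: regluing.}
Using $t$ and \eqref{eq:action}, we get a map $G_\emptyset\to P\times\Theta\to P'$.
Define
\begin{equation}\label{eq:twisted}
F_n=G\sqcup_{G_\emptyset}P'.
\end{equation}
The space $F_n(X)(T)$ is the disjoint union of $P'(X,T)$ and of the components of $\Phi(X,T)$ of nonempty support.
It is essentially $\kappa$-small, so we may take $F_n$ to have values in $\Sp$.

Fix $T$.
The natural map $t:G(-,T)\to\Theta(T)$ factors through $w_T$, so it is naturally homotopic to a constant.
The value of this constant gives an equivalence $P(-,T)\simeq P'(-,T)$ which identifies the spans in \eqref{eq:untwisted} and \eqref{eq:twisted}.
This proves (i).

Each $\Theta(T)$ is connected, so \eqref{eq:action} induces a natural bijection $\pi_0P\cong\pi_0P'$ that respects the maps from $\pi_0G_\emptyset$.
Since $\pi_0$ preserves pushouts, we get (ii).

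If $\emptyset\neq S\subseteq T$, then $a_S$ has nonempty support.
Its component is thus the same as in $\Phi$, and it is contractible by Lemma~\ref{lem:cube}(iii).
The map $a_\emptyset$ is the point $\mathrm{id}_K$ of $P(K,T)$, and the corresponding component of $P'(K,T)$ is $\Theta(T)$.
So $C_\emptyset=\Theta$, which proves (iii).
\end{proof}

\begin{takeaway}
\noindent\textbf{Section summary.}
At each point of the sphere $Q$, the map $F_n$ agrees with a representable functor.
Globally it is twisted: the spaces $C_S$ with $S\neq\emptyset$ provide compatible local sections of $C_\emptyset$, but there is no global section.
The price is that $F_n$ is only defined on an $n$-skeleton.
\end{takeaway}

\section{Elementary Models: Ultraproducts, Gluing, and Strictification}\label{sec:models}

\begin{definition}[elementary model]
An \emph{elementary model} is a small locally cartesian closed $\infty$-category $\CC$ with finite colimits, equipped with the following.
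\begin{enumerate}[label=(E\arabic*)]
\item An algebra $1\to N\to N$ such that the space $\Alg(N,Y)$ of algebra maps to any algebra $1\to Y\to Y$ is contractible.
\item Classes of maps $\KK_0\subseteq\KK_1\subseteq\cdots$ that contain $N\to1$ and all monomorphisms, and are closed under pullback, composition, diagonals, dependent products, and finite colimits in slices.
\item For each $k$, a map $\tilde U_k\to U_k$ that is terminal among $\KK_k$-maps and pullback squares, such that $U_k\to1$ lies in $\KK_{k+1}$.
\end{enumerate}
\end{definition}

Choose inaccessibles $\kappa_0<\kappa_1<\cdots<\kappa$, with all spaces of Lemma~\ref{lem:cube}, for all $n$, being $\kappa_0$-small.
For every finite poset $R$, the $\infty$-category $\Fun(R,\Sp)$ is an elementary model, where $\KK_k$ consists of the maps with $\kappa_k$-small fibres \cite[Sec.~6.1.6]{HTT}.

\subsection{Ultraproducts and gluing}

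The ultraproduct of a sequence of $\infty$-categories is formed in each simplicial degree.

\begin{lemma}[cf.~\cite{Rasekh}]\label{lem:ultra}
An ultraproduct of elementary models is an elementary model, and all its structure is computed factorwise.
\end{lemma}

\begin{proof}
Ultraproducts commute with finite limits of simplicial sets and with exponentials by finite simplicial sets.
They therefore commute with mapping spaces, slices, and cores.
A morphism is invertible if and only if it is so in almost all factors, and an ultraproduct of equivalences of Kan complexes is an equivalence.
Each of the required universal properties says that certain maps between Kan complexes formed in these ways are equivalences, so it is inherited from the factors.
\end{proof}

For a functor $F:\EE\to\EE'$, the \emph{gluing} of $F$ is the comma $\infty$-category whose objects $(X,X')$ consist of $X\in\EE$, $X'\in\EE'$, and a map $X'\to FX$.
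We call $X$ the \emph{open part} and $X'$ the \emph{closed part}.

\begin{lemma}[cf.~\cite{inverse}]\label{lem:glue}
Let $F:\EE\to\EE'$ be a functor between elementary models that preserves finite limits and each class $\KK_k$.
Then the gluing $\CC$ of $F$ is an elementary model.
\end{lemma}

\begin{proof}
Finite limits and colimits are computed in the two parts separately.
Mapping spaces are given by
\[
\Map\big((X,X'),(Y,Y')\big)=\Map(X,Y)\times_{\Map(X',FY)}\Map(X',Y').
\]
From this we read off the exponentials:
\begin{equation}\label{eq:exp}
(Y,Y')^{(X,X')}=\big(Y^X,\;F(Y^X)\times_{(FY)^{X'}}{Y'}^{X'}\big).
\end{equation}
The slice over $(X,X')$ is the gluing of the left exact functor $\EE/X\to\EE'/X'$ that sends $Y$ to $FY\times_{FX}X'$.
So all slices are cartesian closed.

Let $N$ and $N'$ be the initial algebras of $\EE$ and $\EE'$, and let $N'\to FN$ be the unique algebra map.
The algebra maps from $(N,N')$ to $(Y,Y')$ form the contractible space $\Alg(N,Y)\times_{\Alg(N',FY)}\Alg(N',Y')$.
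This is (E1).

Let a map of $\CC$ belong to $\KK_k$ if both of its parts do.
Dependent products are built from finite limits and exponentials in slices, so (E2) follows from \eqref{eq:exp}.

By closure under composition and diagonals, a $\KK_k$-map into $(X,X')$ is the same as a $\KK_k$-map $Y\to X$ together with a $\KK_k$-map $Y'\to FY\times_{FX}X'$.
Let $U_k$ and $U'_k$ be the classifiers in $\EE$ and $\EE'$.
Let $U''_k$ be the exponential of $FU_k\times U'_k$ by $F\tilde U_k$ in $\EE'/FU_k$.
A map $(X,X')\to(U_k,U_k'')$ consists of a map $X\to U_k$, classifying some $Y$, and a map $FY\times_{FX}X'\to U'_k$.
So $(U_k,U''_k)$ classifies $\KK_k$.
Both of its parts are in $\KK_{k+1}$ by the closure properties, which gives (E3).
\end{proof}

We will use the functor $j_*X=(X,FX)$, which is right adjoint to taking the open part.
It preserves finite limits, and \eqref{eq:exp} gives
\begin{equation}\label{eq:two-exps}
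(j_*Y)^{(X,X')}\simeq j_*(Y^X),\qquad(1,Y')^{(X,X')}\simeq(1,{Y'}^{X'}).
\end{equation}
The same formulas hold in slices.

\subsection{Strictification}

\begin{lemma}\label{lem:strict}
For every elementary model $\CC$, there is a model of HoTT with propositional resizing whose contexts present objects of $\CC$.
Up to equivalence, its types in $\UU_k$ are the $\KK_k$-maps, and up to homotopy, its terms are their sections.
All type formers are interpreted by the corresponding universal constructions of $\CC$.
\end{lemma}

\begin{proof}
Present the presheaves of spaces on $\CC$ by the injective model structure on simplicial presheaves over a simplicial category.
We use the following results of Shulman \cite[Secs.~5, 6, 8]{strict}.
The underlying category is a presheaf topos, the cofibrations are the monomorphisms, and the fibrations model $\Pi$-, $\Sigma$-, unit and identity types with function extensionality.
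For each sufficiently large inaccessible $\lambda$, the fibrations with $\lambda$-small fibres are the pullbacks of a univalent fibration with fibrant base.
This fibration has the \emph{realignment} property: a classifying square for the restriction of a small fibration along a monomorphism extends to a classifying square for the whole fibration.

\emph{Universes.}
Call a fibration \emph{$k$-representable} if its homotopy pullback to every representable presents a $\KK_k$-map.
The Yoneda embedding preserves finite limits and dependent products, so these fibrations are closed under $\Pi$, $\Sigma$, and identity types.

Choose inaccessibles $\lambda_0<\lambda_1<\cdots$, each large enough for the objects chosen before it.
Inside the universe for $\lambda_k$, let $\VV_k$ be the subobject over which the universal fibration is $k$-representable.
It is objectwise a union of components.
Its inclusion is therefore a fibration, and $\VV_k$ is fibrant and inherits univalence and realignment.
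It presents $U_k$, because a univalent family embeds as the subobject of the object classifier that consists of its pullbacks~\cite{GK}.
In particular, $\VV_k$ has a code in $\VV_{k+1}$.

Choose a classifying map $\VV_k\to\VV_{k+1}$, factor it as a monomorphism followed by a trivial fibration, and replace $\VV_{k+1}$ by the middle object.
This preserves the properties above.
Doing so inductively, we get a chain of monomorphisms $\VV_0\subseteq\VV_1\subseteq\cdots$.
A type over $\Gamma$ is now a map from $\Gamma$ to some $\VV_k$, where we identify maps along these inclusions.
Substitution is composition.

As in \cite{KL}, it suffices to interpret each rule over the generic context $\Xi_k$ of its premises at level $k$.
These contexts present objects of $\CC$, and $\Xi_k\to\Xi_{k+1}$ is a monomorphism.
Cumulativity requires that the choice over $\Xi_{k+1}$ extend the choice over $\Xi_k$ (cf.~\cite{GSS}).
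For the codes of $\Pi$-, $\Sigma$-, and identity types, realignment achieves this.
The path induction operator and the witnesses of the axioms are sections of trivial fibrations, and such sections extend along monomorphisms.
Resizing holds because all monomorphisms are in $\KK_0$.
The empty type is any small fibrant presentation of the initial object of $\CC$; its eliminator is again a section of a trivial fibration.

\emph{Pushouts.}
Over the generic span in $\VV_k$, consider the cocones in $\VV_k$ that are pushouts in the relevant slice of $\CC$.
They form a union of components in the fibration of all cocones.
By (E2) and univalence, its fibres are contractible.
So we can choose such cocones compatibly in $k$.

Let $Z_0$ be the chosen vertex, and let $f:B_1\sqcup B_2\to Z_0$ be given by the two legs, where $\sqcup$ is the coproduct of simplicial presheaves.
Let $Z\to Z_0$ be the partial map classifier of $f$ in the slice over $Z_0$ (cf.~\cite{GS}).
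Then $f$ factors as a monomorphism $B_1\sqcup B_2\to Z$ followed by a trivial fibration $Z\to Z_0$.
This factorisation is stable under pullback and preserves smallness of fibres.
We take $Z$ as the pushout type.
Realignment gives compatible codes for it, and the path constructor lifts along the trivial fibration.
Coproducts and the circle are special cases.

\emph{Natural numbers.}
Present $1\to N\to N$ by a strict algebra on a fibrant object $Z_0$.
The small object argument in the category of strict algebras gives an algebra map $Z\to Z_0$ which is a trivial fibration, and such that $Z$ lifts against every algebra map that is a trivial fibration.
We take $Z$ as the type of natural numbers, and we choose it before $\lambda_0$.

\emph{Eliminators.}
Let $Z$ be either of these types, and work over the generic context of a family $C$ on $Z$ with methods for the constructors.
By the universal property in $\CC$, the type of sections $\sigma$ of $C$ together with paths witnessing the computation rules is contractible~\cite{AGS,Sojakova}.
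Choose such data compatibly in $k$, and put
\[
\bar Z\defeq\Sigma(z:Z).\,\Sigma(c:C\,z).\,c=\sigma\,z.
\]
The projection $\bar Z\to Z$ is a trivial fibration.
The methods and the chosen paths lift the point constructors to $\bar Z$.
For example, the successor sends $(z,c,e)$ to the successor of $z$, the step method applied to $c$, and the path obtained from $e$ and the computation rule.

Suppose that a section of $\bar Z\to Z$ commutes strictly with the point constructors.
Its second component is then an eliminator that computes judgmentally on them.
Its third component is a homotopy to $\sigma$ which extends the chosen paths, so the rule for the path constructor transfers from $\sigma$.

It remains to find such sections compatibly in $k$.
For pushouts, we lift against the inclusion of the union of $B_1\sqcup B_2$ with the part of $Z$ over the previous generic context.
For natural numbers, we need compatible algebra sections of $\Pi_{\Xi_k}\bar Z\to Z$.
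These exist because $\Pi_{\Xi_0}\bar Z\to Z$ and the restriction maps $\Pi_{\Xi_{k+1}}\bar Z\to\Pi_{\Xi_k}\bar Z$ are algebra maps and trivial fibrations.
\end{proof}

\begin{takeaway}
\noindent\textbf{Section summary.}
The $\infty$-categorical structure that HoTT needs is stable under ultraproducts and under gluing along left exact functors that respect size.
It can always be presented by a strict model.
\end{takeaway}

\section{The Countermodel}\label{sec:counter}

We now let $n$ vary.
Write $Q_n$ for the poset of Section~\ref{sec:twist}, and put $R_n=Q_n\cup\{\emptyset\}$.
Extend $F_n$ to a map $\sk_n\Sp\to\Fun(R_n,\Sp)$ by right Kan extension, so that $F_n(X)(\emptyset)=\lim_{Q_n}F_n(X)$.
Extend each $C_S\subseteq F_n(K_S)$ by $C_S(\emptyset)=\emptyset$.

By Theorem~\ref{thm:twist}(i), $F_n$ preserves the terminal object, pullback squares, and the classes $\KK_k$.
This makes sense because squares have dimension $2\leq n$.
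It also preserves coproducts, since the spaces $K_T$ and the poset $Q_n$ are connected.

Fix a nonprincipal ultrafilter on the numbers $n\geq2$.
Let $\EE$ be the ultrapower of $\Sp$, and let $\EE'$ be the ultraproduct of the $\Fun(R_n,\Sp)$.
In each simplicial degree, $\sk_n\Sp$ agrees with $\Sp$ for almost all $n$.
The ultraproduct of the $\sk_n\Sp$ is therefore \emph{equal} to $\EE$, and the maps $F_n$ induce a functor of $\infty$-categories
\[
F:\EE\longrightarrow\EE'.
\]
By Lemma~\ref{lem:ultra}, $F$ satisfies the assumptions of Lemma~\ref{lem:glue}.
Let $\CC$ be its gluing, and let $\mathcal M$ be the model of HoTT with resizing that Lemma~\ref{lem:strict} provides.

\begin{lemma}\label{lem:arith}
The natural numbers of $\CC$ are $j_*\N$, and every true sentence of first-order arithmetic holds in $\mathcal M$.
\end{lemma}

\begin{proof}
For a set $I$, Theorem~\ref{thm:twist}(i) and (ii) identify $F_n(I)$ with the constant diagram $I$, naturally in $I$.
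This gives the first claim, and it shows that $j_*$ preserves finite coproducts of sets.
Primitive recursive functions are interpreted by applying $j_*$ to the standard ones, since the results satisfy the same recursion equations.

We show by induction that a formula with truth set $I\subseteq\N^r$ is interpreted by the complemented subobject $j_*I$ of $(j_*\N)^r$.
Atomic formulas and connectives are covered by the preservation of finite limits and finite coproducts.
For the existential quantifier, the surjection from $I$ onto its projection has a section, and so it still has one after applying $j_*$.
On complemented predicates, $\forall$ agrees with $\neg\exists\neg$.
\end{proof}

\begin{theorem}\label{thm:fail}
The type $\Pi(m:\N).\,\Patch(m)$ has no closed term in $\mathcal M$.
\end{theorem}

\begin{proof}
We take for $m$ the global element of $j_*\N$ given by the sequence $n\mapsto n+4$.
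The index types in $\Patch(m)$ are cut out of powers of $\N$ by primitive recursive conditions.
They are thus of the form $j_*I$, where $I$ is the sequence of the corresponding finite sets.
Since $F_n$ preserves coproducts, we can specify a family over $j_*I$ by giving its member for each $n$ and each index, and summing over the indices.
Finite limits and the exponentials in \eqref{eq:two-exps} are then also computed for each $n$ and each index separately.
We leave $n$ implicit.

Consider the following objects of $\CC$, all of which are in $\KK_0$:
\[
\hat A=(A,\emptyset),\qquad D_S=(K_S,C_S),\qquad Y=(1,C_\emptyset).
\]
A map out of $\hat A$ is determined by its open part, so we have maps $a_S:\hat A\to D_S$.
Let $g:D_\emptyset\to Y$ be the identity on the closed part.

\emph{Condition (P1).}
Let $S\supseteq T$.
The map $(K_T)^{K_S}\to(K_T)^A$ is a monomorphism because $a_S$ is acyclic.
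By \eqref{eq:two-exps}, so is $(j_*K_T)^{D_S}\to(j_*K_T)^{\hat A}$.
As $D_T$ is a subobject of $j_*K_T$, the map $(D_T)^{D_S}\to(D_T)^{\hat A}$ is a monomorphism as well.
Hence the type of extensions of $a_T$ along $a_S$ is a proposition.
The map $d:K_S\to K_T$ of the cube satisfies $d\circ a_S\simeq a_T$, so $F_n(d)$ sends $C_S$ into $C_T$ by Theorem~\ref{thm:twist}(ii).
This gives an extension $D_S\to D_T$, and the proposition is contractible.

\emph{Condition (P2).}
Let $S$ and $T$ be nonempty.
By Theorem~\ref{thm:twist}(iii), $C_S$ is the subterminal object of $\Fun(R_n,\Sp)$ supported on the supersets of $S$.
In particular $C_S\times C_T\simeq C_{S\cup T}$.
By \eqref{eq:two-exps}, the constant map $Y\to Y^{D_{S\cup T}}$ is an equivalence on the open part, and on the closed part it is
\[
C_\emptyset\longrightarrow(C_\emptyset)^{C_{S\cup T}}.
\]
This becomes an equivalence over the subterminal object $C_{S\cup T}$.
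So the constant map is an equivalence over $D_S\times D_T$, as required.

\emph{The conclusion.}
Let $O'$ be the subterminal object of $\Fun(R_n,\Sp)$ supported on $Q_n$, and put $O=(1,O')$.
Then $O$ is a subterminal object of $\CC$, and it is not terminal.
The spaces $K_{\{i\}}$ are nonempty and the $C_{\{i\}}$ cover $O'$.
Thus $O$ is the least subterminal object that receives a map from $\Sigma(i:[m]).\,D_i$, that is, its propositional truncation.

By \eqref{eq:two-exps}, the closed part of $Y^O$ is $(C_\emptyset)^{O'}$.
Its value at $\emptyset\in R_n$ is
\[
\Map(O',C_\emptyset)=\lim_{Q_n}C_\emptyset,
\]
which is empty by Theorem~\ref{thm:twist}(iii).
So $Y^O$ maps to $O$, and hence $\|Y^O\|$ maps to $O$.
It follows that $\|Y^O\|$ has no global element.
A closed term of $\Pi(m:\N).\,\Patch(m)$, applied to the data above, would give one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
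The model $\mathcal M$ satisfies resizing and, by Lemma~\ref{lem:arith}, all true sentences of arithmetic.
One of these is $\Der$.
A proof of $\Eat$ from these axioms would, by Theorem~\ref{thm:eat-patch}, give a closed term of $\Pi(m:\N).\,\Patch(m)$ in $\mathcal M$.
This contradicts Theorem~\ref{thm:fail}.
\end{proof}

One might still hope for an interpreter that works on raw syntax and is not a homomorphism of any kind.
The following rules this out as soon as the interpreter provably gives the type $\Patch(m)$ its intended meaning.

\begin{corollary}\label{cor:reflection}
There is a fragment of HoTT with finitely many universes whose soundness HoTT cannot prove.
Precisely, if $\mathsf{Prov}$ is its provability predicate and $\overline m$ is the numeral for $m$, then
\[
\Pi(m:\N).\;\mathsf{Prov}\big(\ulcorner\Patch(\overline m)\urcorner\big)\to\Patch(m)
\]
is unprovable in HoTT, even with resizing and all true sentences of arithmetic.
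\end{corollary}

\begin{proof}
Reading $\U$ as $\UU_0$ in Lemma~\ref{lem:instances} gives a proof of $\Patch(\overline m)$ for every $m$, with a number of universes that does not depend on $m$.
So the statement that the premise holds for all $m$ is a true sentence of arithmetic.
The claim follows from Lemma~\ref{lem:arith} and Theorem~\ref{thm:fail}.
\end{proof}

\begin{takeaway}
\noindent\textbf{Section summary.}
The glued model contains a derivation of $\Patch(m)$ for each of its natural numbers $m$, and a counterexample for one of them.
It therefore contains no interpreter.
\end{takeaway}

\section{Open Problems and Future Directions}\label{sec:open}

Theorem~\ref{thm:main} shows that the passage to a stronger host theory in \cite{Kraus} cannot be avoided.
No internal notion of model, however it organises its coherences, lets HoTT map a set-level syntax to the standard model.
The other part of Kraus's conjecture, that two-level type theory can eat itself, is not affected by our result.

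Our countermodel is not Boolean, and $\Patch(m)$ follows from excluded middle.
The argument therefore does not decide whether HoTT with excluded middle proves $\Eat$, nor whether $\neg\Eat$ is consistent.
For the latter, it seems natural to iterate the gluing along an infinite chain, so that counterexamples occur densely.

It is also natural to ask how much $\Eat$ gives when it is taken as an axiom.
A homomorphism in our sense carries only two levels of coherence, and we do not know whether one can always be improved to a more coherent one.
Varying the cube of Lemma~\ref{lem:cube} may be a way to separate these levels.

\end{document}
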